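\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{On the microstructures that attain the Hashin--Shtrikman bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all two-phase periodic microstructures that attain the Hashin--Shtrikman bounds on the conductivity or on the bulk modulus. The dimension is arbitrary, and the phases are only assumed to be measurable. The optimal sets are in one-to-one correspondence with the measures carried by the points at which some convex function is infinitely curved. Open optimal sets correspond to atomic measures: they consist of convex grains, whose centers and volumes can be prescribed freely. In particular, the Vigdergauz structure is the only optimal structure with one connected inclusion per cell. The same classification gives all bounded sets for which the P\'olya--Szeg\H{o} inequality for the polarization tensor is an equality.
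\end{abstract}

\section{Introduction}

The effective conductivity of a mixture of two conductors in given proportions obeys the bounds of Hashin and Shtrikman, whatever the geometry of the mixture. A geometry for which one of the bounds becomes an equality is called optimal. Our subject is the problem of finding all optimal geometries.

Let us recall the bounds and the oldest example. Let $\Lambda$ be a lattice in $\R^d$, $d\ge2$, and let $\Om$ be a measurable subset of $\T=\R^d/\Lambda$ with volume fraction $\theta\in(0,1)$. The conductivity $\sigma$ equals $\sigma_2$ in $\Om$ and $\sigma_1$ elsewhere, where $\sigma_1\ne\sigma_2$ are positive. For $e\in\R^d$ let $u$ be the solution of $\nabla\cdot\sigma\nabla u=0$ such that $u-e\cdot x$ is periodic, and define a matrix $M$ by
\begin{equation}\label{M}
Me=\frac1s\int_\Om\nabla u\,dx,\qquad s=\frac{\sigma_1}{\sigma_2-\sigma_1}.
\end{equation}
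The effective conductivity is $\sigma_*=\sigma_1(I+M/|\T|)$, and
\begin{equation}\label{HS}
|\Om|\tr M^{-1}\le ds+1-\theta\quad\text{if }\sigma_2>\sigma_1,\qquad
|\Om|\tr M^{-1}\ge ds+1-\theta\quad\text{if }\sigma_2<\sigma_1 .
\end{equation}
For isotropic $\sigma_*$ these are the lower and upper bounds of Hashin and Shtrikman \cite{HS62}. The general form is due to Murat and Tartar \cite{Ta} and to Lurie and Cherkaev \cite{LC}. If we fill $\T$, up to a null set, with disjoint balls, and let $\Om$ be the union of the concentric balls whose radii are $\theta^{1/d}$ times as large, then equality holds. This is the assemblage of coated spheres.

Many other optimal geometries have been found since then. Some of them, such as laminates of higher rank and the structures of Sigmund \cite{Si}, are limits of sequences of sets; see \cite{Mi}. Vigdergauz \cite{Vi} discovered plane structures that are exactly optimal and have a single smooth inclusion in each cell, and Grabovsky and Kohn \cite{GK} gave a detailed analysis of them by means of elliptic functions. Liu, James and Leo \cite{LJL1,LJL2} constructed optimal sets in every dimension, with one or several inclusions per cell, as coincidence sets of obstacle problems. They named them E-inclusions.

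The same question arises for a bounded set $\Om\subset\R^d$. If we require $\nabla u-e\in L^2(\R^d)$, then \eqref{M} defines the polarization tensor, and \eqref{HS} holds with $\theta=0$ \cite{Li,CV}. It follows that the ball minimizes $|\tr M|$ for given volume, as P\'olya and Szeg\H{o} had conjectured. Kang and Milton \cite{KM} and Liu \cite{Liu08} proved that a connected Lipschitz domain for which equality holds in \eqref{HS} is an ellipsoid. Connectedness cannot be dropped, as the examples of Cherepanov \cite{Ch}, of Kang, Kim and Milton \cite{KKM}, and of Liu \cite{Liu08} show.

Thus there is a rich supply of examples, and a rigidity theorem for one isolated inclusion. As far as we know, the totality of optimal sets has not been described, and it has not been decided in general whether a periodic optimal structure with one inclusion per cell is unique. We answer both questions here.

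We treat the two settings together. Let $X$ be either $\T$ or $\R^d$. When $X=\T$, sets, functions and measures on $X$ are identified with periodic ones on $\R^d$. When $X=\R^d$, sets in $X$ are assumed to be bounded, and densities and measures on $X$ to have compact support. Sets that differ by a null set are identified. Fix $m$ with $0<m<|X|$ and put $\theta=m/|X|$, so that $\theta=0$ if $X=\R^d$. For a function $0\le\rho\le1$ on $X$ with integral $m$, let $N_\rho$ be the solution of
$$
\Delta N_\rho=\rho-\theta
$$
which is periodic with mean zero if $X=\T$, and is the Newtonian potential of $\rho$ if $X=\R^d$. We write $N_\Om$ when $\rho$ is the characteristic function $\chi_\Om$. It is well known (see Lemma \ref{lem:equality}) that a set $\Om$ of volume $m$ gives equality in \eqref{HS} if and only if
\begin{equation}\label{opt}
\nabla^2N_\Om=B\quad\text{a.e. in }\Om,\qquad B=(1-\theta)Q,
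\end{equation}
for a constant symmetric matrix $Q\ge0$ of trace one. We then say that $\Om$ is \emph{$Q$-optimal}. In this case $M=m(sI+B)^{-1}$, so $Q$ specifies which tensor on the bound is attained. The Hashin--Shtrikman bounds on the bulk modulus \cite{HS63} are attained exactly when \eqref{opt} holds with $Q=I/d$. A singular $Q$ occurs only for cylinders over optimal sets of lower dimension, and so \emph{we fix a positive definite $Q$}.

To a $Q$-optimal set we associate a map $P:X\to X$ and a measure $\mu_\Om$ on $X$:
\begin{equation}\label{P}
P(x)=x-B^{-1}\nabla N_\Om(x),\qquad \mu_\Om(A)=|\Om\cap P^{-1}(A)| .
\end{equation}
In the assemblage of coated spheres, $P$ sends each core to its center. In general we think of $\mu_\Om$ as the distribution of the centers of $\Om$.

For a convex function $\varphi:\R^d\to\R$, let $S(\varphi)$ be the set of points $p$ with the following property: for every $C>0$ there are $\xi\in\R^d$ and $r>0$ such that
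\begin{equation}\label{S}
\varphi(p+z)\ge\varphi(p)+\xi\cdot z+C|z|^2\quad\text{for }|z|\le r .
\end{equation}
This is a Borel set, since for fixed $C$ and $r$ the points $p$ admitting such a $\xi$ form a closed set. We call a nonnegative measure \emph{pointed} if it is carried by $S(\varphi)$ for some convex $\varphi$. Our main result reads as follows.

\begin{thm}\label{thm:main}
The map $\Om\mapsto\mu_\Om$ is a bijection from the measurable $Q$-optimal subsets of $X$ of volume $m$ onto the pointed measures on $X$ of mass $m$. Moreover, a nonnegative measure on $X$ of mass $m$ is pointed if and only if it is singular with respect to $\tr\Sigma$ for every Radon measure $\Sigma$ on $\R^d$ which takes values in the symmetric positive semidefinite matrices and satisfies $\dv\dv\Sigma=0$.
\end{thm}

The class of pointed measures does not depend on $Q$. Taking for $\Sigma$ the identity matrix times the Lebesgue measure, or $e\otimes e$ times the length on a line of direction $e$, we see that pointed measures are singular, and that the length on a segment is not pointed. On the other hand, we shall see that every measure carried by a purely $1$-unrectifiable set is pointed. This includes the atomic measures, which account for all optimal sets of ordinary regularity.

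\begin{thm}\label{thm:grains}
Let $\Om\subset X$ be a $Q$-optimal set of volume $m$.
\begin{itemize}
\item[(i)] The measure $\mu_\Om$ is purely atomic if and only if $\Om$ is open up to a null set. This is the case whenever $\Om$ has finite perimeter.
\item[(ii)] Every purely atomic measure $\sum_jv_j\delta_{p_j}$ on $X$, with distinct points $p_j$, $v_j>0$ and $\sum_jv_j=m$, equals $\mu_\Om$ for exactly one such $\Om$. This set is the union of pairwise disjoint compact convex grains $K_j=P^{-1}(p_j)$ of volumes $v_j$. If $p_j$ is isolated in $\supp\mu_\Om$, then $K_j$ is strictly convex and its boundary is real analytic.
\item[(iii)] Among the sets in {\rm(ii)}, $\Om$ is also determined by the volumes and the centroids of its grains.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:vig}
For every lattice $\Lambda$, every $\theta\in(0,1)$ and every positive definite $Q$ of trace one there is, up to translations and null sets, exactly one connected open $Q$-optimal subset of $\T$ with volume fraction $\theta$. It is a centrally symmetric, strictly convex body with real analytic boundary.
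\end{cor}

The set in Corollary \ref{cor:vig} is therefore the inclusion constructed in \cite{Vi,GK,LJL1}. At the other extreme, a measure without atoms on a Cantor set of dimension less than one gives an optimal set that contains no ball.

The measures that are not pointed also have a meaning: they describe the limits of optimizing sequences. Put $q(x)=\frac12x\cdot Bx$. A function $0\le\rho\le1$ on $X$ with integral $m$ is called \emph{admissible} if
$$
U_\rho=q-N_\rho\quad\text{is convex on }\R^d .
$$
As in \eqref{P}, let $\mu_\rho$ be the image of $\rho\,dx$ under $P=B^{-1}\nabla U_\rho$.

\begin{thm}\label{thm:limits}
Let $X=\T$. The following are equivalent for $\rho\in L^\infty(\T)$.
\begin{itemize}
\item[(i)] $\rho$ is the weak-$*$ limit of characteristic functions of sets of volume $m$ whose tensors $M$ converge to $m(sI+B)^{-1}$.
\item[(ii)] $\rho$ is admissible.
\item[(iii)] $\rho$ is the weak-$*$ limit of characteristic functions of $Q$-optimal sets of volume $m$ with finitely many grains.
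\end{itemize}
The map $\rho\mapsto\mu_\rho$ is a homeomorphism, for the weak-$*$ topologies, from the admissible functions onto the set of all nonnegative measures of mass $m$ on $\T$.
\end{thm}

The proofs use several known ideas. The relation between \eqref{opt} and obstacle problems is due to Liu, James and Leo \cite{LJL1,LJL2}. For smooth interfaces, one-sided bounds on $\nabla^2N_\Om$ follow from the maximum principle; see \cite{LJL2,Liu10}. For measurable sets we adapt an argument with finite differences of Mortazavi \cite[Lemma 3.1]{Mo}. The functional with which we prescribe $\mu_\rho$ is the dual of the one minimized in a step of the scheme of Jordan, Kinderlehrer and Otto \cite{JKO} for the Coulomb energy (compare \cite{AS}), and its first variation is computed in the manner of Gangbo \cite{Ga}.

Section \ref{sec:convex} shows that optimal sets, and limits of optimizing sequences, are admissible. In Section \ref{sec:class} we show that every measure comes from exactly one admissible function, and then decide when this function takes only the values $0$ and $1$.

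\section{Convexity of the potential}\label{sec:convex}

The goal of this section is the next proposition. Nothing is assumed about the boundaries of the sets.

\begin{prop}\label{prop:convex}
The characteristic function of a $Q$-optimal set of volume $m$ is admissible. So is every function $\rho$ that satisfies {\rm(i)} of Theorem \ref{thm:limits}.
\end{prop}

We begin with the conditions for equality in the bounds. They are standard (see \cite{Mi,LJL2}), but we give the proof, because we need it for measurable sets and with an estimate.

\begin{lem}\label{lem:equality}
Let $\Om\subset X$ be measurable with $|\Om|=m$, and let $R=mM^{-1}$. Then \eqref{HS} holds, and
\begin{equation}\label{deficit}
\int_\Om|\nabla^2N_\Om+sI-R|^2\,dx\le(|s|+1)\,m\,|ds+1-\theta-\tr R| .
\end{equation}
Equality holds in \eqref{HS} if and only if $\nabla^2N_\Om$ is constant a.e. in $\Om$. The constant is then $R-sI$; it is positive semidefinite and has trace $1-\theta$.
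\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection in $L^2(X;\R^d)$ with symbol $k\otimes k/|k|^2$ (and $0$ at $k=0$). Then $\Pi(\chi_\Om e)=(\nabla^2N_\Om)e$. The operator $L=s+\chi_\Om\Pi$ on $L^2(\Om;\R^d)$ is self-adjoint with spectrum in $[s,s+1]$. It is positive definite if $\sigma_2>\sigma_1$. It is negative definite if $\sigma_2<\sigma_1$, since then $s<-1$.

The equation for $u$ says that $\nabla u-e+\Pi(s^{-1}\chi_\Om\nabla u)=0$. Hence $s^{-1}\nabla u=L^{-1}e$ in $\Om$ and $Me=\int_\Om L^{-1}e\,dx$. In particular $M$ is symmetric and invertible, and $\tau=L^{-1}Re$ has mean value $e$ on $\Om$. Consequently
$$
L(e-\tau)=(\nabla^2N_\Om+sI-R)e,\qquad
\int_\Om L(e-\tau)\cdot(e-\tau)\,dx=\int_\Om e\cdot(\nabla^2N_\Om+sI-R)e\,dx .
$$
The sum of the last integrals over an orthonormal basis is $m(ds+1-\theta-\tr R)$. It has the sign of $L$, which is \eqref{HS}. The inequality $\|Lf\|^2\le\|L\|\,|(Lf,f)|$ gives \eqref{deficit}. Finally, if $\nabla^2N_\Om$ equals a constant matrix $B'$ in $\Om$, then $Le=(sI+B')e$, and so $R=sI+B'$. Here $\tr B'=1-\theta$, and
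\begin{equation}\label{pos}
m\,e\cdot B'e=\|\Pi(\chi_\Om e)\|^2\ge0 .
\end{equation}
\end{proof}

By \eqref{pos}, $B'e=0$ holds if and only if $\p_e\chi_\Om=0$. For $e\ne0$ this is impossible when $X=\R^d$. When $X=\T$, it shows that $\ker B'$ is the orthogonal complement of the frequencies of $\chi_\Om$, and so is spanned by vectors of $\Lambda$. Then $\Om$ is a cylinder over a subset of a torus of lower dimension, which satisfies \eqref{opt} with a positive definite matrix. Our arguments on the torus are valid for $d=1$ as well, so no generality is lost by assuming $Q>0$.

Let us also recall why the bulk modulus leads to \eqref{opt}. Let the bulk and shear moduli $(\kappa,G)$ be $(\kappa_2,G_2)$ in $\Om\subset\T$ and $(\kappa_1,G_1)$ elsewhere. They are positive, with $\kappa_1\ne\kappa_2$ and $G_1\ne G_2$. Write $\la\cdot\ra$ for the mean over $\T$, and $\varepsilon^D$ and $\omega$ for the traceless symmetric part and the antisymmetric part of $\nabla w$. The effective bulk modulus $\kappa_*$ is the minimum, over periodic vector fields $w$, of
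\begin{align*}
\la\kappa(1+\dv w)^2+2G|\varepsilon^D|^2\ra
&=\Big[\la(\kappa+\gamma)(1+\dv w)^2\ra-\gamma+2G_1\la|\omega|^2\ra\Big]\\
&\quad+2(G_2-G_1)\la\chi_\Om|\varepsilon^D|^2\ra ,
\end{align*}
where $\gamma=2G_1(d-1)/d$. The minimum of the bracket is the Hashin--Shtrikman value $\la(\kappa+\gamma)^{-1}\ra^{-1}-\gamma$. Up to constants it is attained only at $w=a\nabla N_\Om$, for a certain $a\ne0$. If the last term does not vanish for this $w$, then $\kappa_*$ differs from that value, whichever the sign of $G_2-G_1$. If it vanishes, then $w$ is a critical point of the convex energy, and $\kappa_*$ equals that value. Thus the bound is attained if and only if \eqref{opt} holds with $Q=I/d$.

\begin{proof}[Proof of Proposition \ref{prop:convex}]
Let first $\Om\subset X$ be any measurable set of volume $m$, and write $\chi=\chi_\Om$ and $U=q-N_\Om$. Then $\Delta U=1-\chi$, so $U\in W^{2,r}_{\rm loc}$ for all $r<\infty$. Fix a unit vector $e$ and a number $H>0$. For $0<h\le H$ put
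$$
v=\p_eU,\qquad f_h(x)=v(x+he)-v(x),\qquad g_h=\min(f_h,0).
$$
These functions are continuous and belong to $H^1_{\rm loc}$. If $X=\T$, then $f_h$ is periodic and its mean is $h\,e\cdot Be>0$. If $X=\R^d$, then $\p_ev\to e\cdot Be$ at infinity, so $f_h>0$ outside a ball independent of $h$. In both cases we may test the equation $\Delta f_h=-\p_e(\chi(\cdot+he)-\chi)$ with $g_h$, and we obtain
\begin{align*}
\int_X|\nabla g_h|^2\,dx
&=-\int_{\{f_h<0\}}\big(\chi(x+he)-\chi(x)\big)\big(\p_ev(x+he)-\p_ev(x)\big)\,dx\\
&\le\int_{\{f_h<0\}}\big(\chi(x)\,\p_ev(x+he)+\chi(x+he)\,\p_ev(x)\big)\,dx+2\int_\Om|\p_ev|\,dx .
\end{align*}
The function $v$ is absolutely continuous on almost every line of direction $e$. Hence, for almost every $x$, the functions $h\mapsto g_h(x)$ and $h\mapsto g_h(x-he)$ are absolutely continuous and vanish at $h=0$, and their derivatives are
$$
\chi_{\{f_h<0\}}(x)\,\p_ev(x+he)\quad\text{and}\quad\chi_{\{f_h<0\}}(x-he)\,\p_ev(x-he).
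$$
We replace $x$ by $x-he$ in the term containing $\chi(x+he)\,\p_ev(x)$ and integrate in $h$. Since $g_H\le0$, this gives
\begin{align}
\int_0^H\!\!\int_X|\nabla g_h|^2\,dx\,dh
&\le\int_\Om\big(g_H(x)+g_H(x-He)\big)\,dx+2H\int_\Om|\p_ev|\,dx\nonumber\\
&\le2H\int_\Om|\nabla^2N_\Om-B|\,dx .\label{key}
\end{align}

If $\Om$ is $Q$-optimal, then $g_h$ is constant for almost every $h$. The constant is zero, because $f_h$ is positive somewhere. By continuity $f_h\ge0$ for all $h\in(0,H]$. So $\p_eU$ is nondecreasing in the direction $e$ for every $e$, and $U$ is convex.

Now let $X=\T$, and let $\chi_{\Om_n}\to\rho$ as in (i) of Theorem \ref{thm:limits}. Then $0\le\rho\le1$, the integral of $\rho$ is $m$, and $N_{\Om_n}\to N_\rho$ in $C^1(\T)$. By \eqref{deficit}, the right-hand side of \eqref{key} for $\Om_n$ tends to zero. The functions $g_h$ formed with $\Om_n$ converge uniformly to those formed with $U_\rho$. By Poincar\'e's inequality the latter are constant for almost every $h$, and we conclude as before.
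\end{proof}

\section{Optimal sets and pointed measures}\label{sec:class}

\subsection{Admissible functions and a lemma}

Let $\rho$ be admissible and $U=U_\rho$. Since $U$ is convex and $\Delta U=1-\rho$, we have
\begin{equation}\label{hess}
0\le\nabla^2U\le I,\qquad\text{and for a.e. }x:\quad\nabla^2U(x)=0\iff\rho(x)=1 .
\end{equation}
So $P=B^{-1}\nabla U$ is a Lipschitz map of $\R^d$, and $P(x)-x$ is bounded. If $X=\T$, then $P$ commutes with the translations by $\Lambda$. Thus it acts on $\T$, and the periodic extension of $\mu_\rho$ is the image of the periodic extension of $\rho\,dx$. By \eqref{hess} and Proposition \ref{prop:convex}, \emph{a set of volume $m$ is $Q$-optimal if and only if its characteristic function is admissible}.

We shall use the following consequence of \eqref{hess} several times. If $Z\subset\R^d$ is a Borel set, then
\begin{equation}\label{crit}
\mu_\rho(\R^d\setminus Z)=0\ \text{ and }\ \nabla P=0\text{ a.e. in }P^{-1}(Z)
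\quad\Longrightarrow\quad\rho=\chi_{P^{-1}(Z)} .
\end{equation}
Indeed, the first condition gives $\rho=0$ a.e. outside $P^{-1}(Z)$, and the second gives $\rho=1$ a.e. inside.

For a continuous function $w$ on $\R^d$ of at most logarithmic growth, put
$$
w^\sharp(p)=\max_{x\in\R^d}\big(w(x)-q(x-p)\big).
$$
The function $w^\sharp+q$ is convex, and $w^\sharp$ is periodic if $w$ is. If $\rho$ is admissible, then $N_\rho(x)-q(x-p)=Bp\cdot x-U(x)-q(p)$ is concave in $x$. Therefore
\begin{equation}\label{argmax}
N_\rho(x)-q(x-p)\le N_\rho^\sharp(p),\quad\text{with equality if and only if }P(x)=p .
\end{equation}
In particular, $P^{-1}(p)$ is a nonempty compact convex subset of $\R^d$ for each $p\in\R^d$.

The next lemma relates the two descriptions of pointed measures.

\begin{lem}\label{lem:sigma}
Let $\varphi:\R^d\to\R$ be convex, and let $\Sigma$ be a Radon measure on $\R^d$ with values in the positive semidefinite matrices such that $\dv\dv\Sigma=0$. Then $\tr\Sigma(S(\varphi))=0$.
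\end{lem}

\begin{proof}
Let $F$ be a compact subset of $S(\varphi)$, contained in $\{|p|<a\}$. Choose $K>0$ so large that $\pi(p)=K(|p|^2-4a^2)$ is smaller than $\varphi$ for $|p|\le a$ and larger than $\varphi$ for $|p|=3a$. We replace $\varphi$ by $\max(\varphi,\pi)$ for $|p|\le3a$ and by $\pi$ for $|p|>3a$. The new function, still called $\varphi$, is convex and is unchanged for $|p|\le a$.

Fix $C>0$. For $p\in F$ choose $\xi$ and $r<a-|p|$ such that \eqref{S} holds with $3C$ in place of $C$, and put
$$
\pi_p(p+z)=\varphi(p)+\xi\cdot z+C|z|^2+Cr^2 .
$$
Then $\pi_p>\varphi$ at $z=0$ and $\pi_p<\varphi$ for $|z|=r$. Hence the function $\varphi_p$, equal to $\max(\varphi,\pi_p)$ for $|z|\le r$ and to $\varphi$ elsewhere, is convex. Finitely many of the open sets $\{\varphi_p>\varphi\}$ cover $F$. Let $\psi$ be the maximum of the corresponding functions $\varphi_p$. It is convex and equals $\pi$ for $|p|\ge3a$. In the open set $\{\psi>\varphi\}\supset F$ it is locally the maximum of some of the polynomials $\pi_p$, so $\nabla^2\psi\ge2CI$ there.

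Let $\psi_\epsilon$ and $\pi_\epsilon$ be mollifications of $\psi$ and $\pi$. For small $\epsilon$ the function $\psi_\epsilon-\pi_\epsilon$ has compact support in $D=\{|p|<4a\}$. Moreover $\nabla^2\psi_\epsilon\ge0$ everywhere, $\nabla^2\psi_\epsilon\ge2CI$ on $F$, and $\nabla^2\pi_\epsilon=2KI$. From $\dv\dv\Sigma=0$ we get
$$
2C\tr\Sigma(F)\le\int_D\nabla^2\psi_\epsilon:d\Sigma=\int_D\nabla^2\pi_\epsilon:d\Sigma=2K\tr\Sigma(D).
$$
As $K$ and $D$ do not depend on $C$, we have $\tr\Sigma(F)=0$. The lemma follows by inner regularity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The main step is to prescribe the measure.

\begin{prop}\label{prop:exist}
For every nonnegative measure $\mu$ on $X$ of mass $m$ there is exactly one admissible $\rho$ with $\mu_\rho=\mu$.
\end{prop}

\begin{proof}
\emph{Uniqueness.} Let $\rho_1$ and $\rho_2$ be two such functions, with potentials $N_1,N_2$ and maps $P_1,P_2$. By \eqref{argmax},
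$$
N_2-N_1\le(N_2^\sharp-N_1^\sharp)\circ P_1,\qquad N_1-N_2\le(N_1^\sharp-N_2^\sharp)\circ P_2 .
$$
We integrate the first inequality against $\rho_1$ and the second against $\rho_2$, and add. The right-hand sides cancel, since $\mu_{\rho_1}=\mu_{\rho_2}$. Thus
\begin{equation}\label{energy}
\int_X|\nabla(N_1-N_2)|^2\,dx=\int_X(\rho_1-\rho_2)(N_2-N_1)\,dx\le0 .
\end{equation}
For $X=\R^d$ the integration by parts is justified because $\rho_1-\rho_2$ has compact support and integral zero. Hence $\rho_1=\rho_2$.

\medskip
\emph{Existence for $X=\T$.} For Lipschitz functions $w$ on $\T$ define
$$
J(w)=E(w)+\int_\T w^\sharp\,d\mu,\qquad E(w)=\int_\T\Big(\frac12|\nabla w|^2-\theta w\Big)dx .
$$
Since $\theta|\T|=m$, adding a constant to $w$ does not change $J$. Let $\mathcal C$ be the set of $w\in H^1(\T)$ with mean zero such that $\nabla^2w\le B$ and $\Delta w\ge-\theta$ in the sense of distributions. For such $w$ the matrix $B-\nabla^2w$ is nonnegative with trace at most $1$, and so it is a bounded function. Hence $\mathcal C$ is compact in $C^1(\T)$. It contains $0$, and $J$ is continuous on it. Let $N$ be a minimizer of $J$ in $\mathcal C$.

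We claim that $N$ minimizes $J$ among all Lipschitz functions. Given such a function $w$, put
$$
\psi(x)=\min_{p\in\R^d}\big(q(x-p)+w^\sharp(p)\big).
$$
Then $\psi$ is periodic, $w\le\psi$ and $\psi^\sharp\le w^\sharp$. The function $\psi-q$ is concave, being an infimum of affine functions. So $\psi$ is continuous and
\begin{equation}\label{semi}
\tfrac12\big(\psi(x+z)+\psi(x-z)\big)-q(z)\le\psi(x)\quad\text{for all }x,z .
\end{equation}
Since $\theta>0$, the functional $E$ is coercive on $\{v\in H^1(\T):v\le\psi\}$. Its minimizer $\bar w$ in this set satisfies
\begin{equation}\label{VI}
\int_\T\nabla\bar w\cdot\nabla\eta\,dx\ge\theta\int_\T\eta\,dx\quad\text{for all }\eta\in H^1(\T)\text{ with }\bar w+\eta\le\psi .
\end{equation}
Taking $\eta\le0$, we find $\Delta\bar w\ge-\theta$. For $z\in\R^d$ let
$$
w_z=\tfrac12\big(\bar w(\cdot+z)+\bar w(\cdot-z)\big)-q(z),\qquad\eta=\max(w_z-\bar w,0).
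$$
We have $\Delta w_z\ge-\theta$, and $w_z\le\psi$ by \eqref{semi}. Hence \eqref{VI} applies to $\eta$, and
$$
\int_\T\nabla w_z\cdot\nabla\eta\,dx\le\theta\int_\T\eta\,dx\le\int_\T\nabla\bar w\cdot\nabla\eta\,dx .
$$
Comparing the outer terms gives $\nabla\eta=0$, and then the second inequality gives $\eta=0$. So $w_z\le\bar w$ for every $z$, which implies $\nabla^2\bar w\le B$. Thus $\bar w$ belongs to $\mathcal C$ up to a constant. Since $E(\bar w)\le E(w)$ and $\bar w^\sharp\le\psi^\sharp\le w^\sharp$, we get $J(N)\le J(\bar w)\le J(w)$. This proves the claim.

Put $\rho=\Delta N+\theta$. Because $N\in\mathcal C$, this function is admissible and $N=N_\rho$. Let $f\in C^\infty(\T)$ and $g=f\circ P$, which is a Lipschitz function on $\T$. Fix $p$, and let $x_\epsilon$ be a point at which the maximum defining $(N+\epsilon g)^\sharp(p)$ is attained. By \eqref{argmax},
$$
\epsilon f(p)\le(N+\epsilon g)^\sharp(p)-N^\sharp(p)\le\epsilon g(x_\epsilon).
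$$
As $\epsilon\to0$ the points $x_\epsilon$ stay bounded, and their limit points maximize $N-q(\cdot-p)$. These limit points lie in $P^{-1}(p)$, so $g(x_\epsilon)\to f(p)$. By dominated convergence,
$$
0=\frac{d}{d\epsilon}\Big|_{\epsilon=0}J(N+\epsilon g)
=\int_\T(\nabla N\cdot\nabla g-\theta g)\,dx+\int_\T f\,d\mu
=-\int_\T(f\circ P)\rho\,dx+\int_\T f\,d\mu .
$$
Hence $\mu_\rho=\mu$.

\medskip
\emph{Existence for $X=\R^d$.} For large $n$ we apply the previous step to the periodic extension of $\mu$ on $\R^d/(n\Z)^d$, with $\theta_n=m/n^d$ and $B_n=(1-\theta_n)Q$. This gives $\rho_n$, $N_n$ and $P_n$. Let $\Gamma$ be the fundamental solution of $\Delta$, and $\Gamma_n$ the periodic solution of $\Delta\Gamma_n=\delta_0-n^{-d}$. By scaling, $|\nabla\Gamma_n-\nabla\Gamma|\le Cn^{1-d}$ in the cube $Y_n=[-n/2,n/2]^d$. In particular $|\nabla\Gamma_n(x)|\le C|x|^{1-d}$ there. Since $0\le\rho_n\le1$ and $\rho_n$ has mass $m$ in $Y_n$, the functions $\nabla N_n$ are bounded uniformly in $n$, and so are $P_n(x)-x$.

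Now $P_n(x)\in\supp\mu+(n\Z)^d$ for almost every $x$ with $\rho_n(x)>0$. Hence, for large $n$, the functions $\rho_n\chi_{Y_n}$ vanish outside a fixed ball, and $P_n$ maps $\rho_n\chi_{Y_n}\,dx$ to $\mu$. A subsequence converges weakly-$*$ to a function $0\le\rho\le1$ with compact support and integral $m$. Along it $\nabla N_n\to\nabla\Gamma*\rho=\nabla N_\rho$ locally uniformly. Thus $\nabla U_\rho$ is a limit of monotone maps, so $\rho$ is admissible. Moreover $P_n\to P$ locally uniformly, which gives $\mu_\rho=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:exist}, it suffices to show that the following are equivalent for an admissible $\rho$:
\begin{itemize}
\item[(a)] $\rho$ is a characteristic function;
\item[(b)] $\mu_\rho$ is pointed;
\item[(c)] $\mu_\rho$ is singular with respect to $\tr\Sigma$ whenever $\Sigma\ge0$ and $\dv\dv\Sigma=0$.
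\end{itemize}
We work in $\R^d$ and write $U=U_\rho$.

Assume (a), say $\rho=\chi_\Om$, and consider the finite convex function
$$
\varphi(p)=N_\rho^\sharp(p)+q(p)=\max_{y\in\R^d}\big(Bp\cdot y-U(y)\big).
$$
By \eqref{hess} and Rademacher's theorem applied to $\nabla U$, for almost every $x\in\Om$ we have
$$
U(x+y)=U(x)+\nabla U(x)\cdot y+o(|y|^2)\quad\text{as }y\to0 .
$$
Take such an $x$ and let $p=P(x)$. Then $\nabla U(x)=Bp$ and $\varphi(p)=Bp\cdot x-U(x)$. For any fixed $t>0$ we get, as $z\to0$,
$$
\varphi(p+z)\ge B(p+z)\cdot(x+tz)-U(x+tz)=\varphi(p)+Bx\cdot z+t\,z\cdot Bz+o(|z|^2).
$$
Since $B$ is positive definite and $t$ is arbitrary, $p\in S(\varphi)$. So $\mu_\rho$ is carried by $S(\varphi)$, which is (b).

Lemma \ref{lem:sigma} shows that (b) implies (c).

Assume (c), and define
$$
\Sigma(A)=\int_{P^{-1}(A)}B^{-1}(\nabla^2U)B^{-1}\,dx .
$$
This is a positive semidefinite Radon measure, because $P(x)-x$ is bounded. For $\eta\in C_c^\infty(\R^d)$ the vector field $B^{-1}(\nabla\eta)\circ P$ is Lipschitz and has compact support. Since $\nabla P=B^{-1}\nabla^2U$, we have
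$$
0=\int_{\R^d}\dv\big(B^{-1}(\nabla\eta)\circ P\big)\,dx
=\int_{\R^d}\tr\big(B^{-1}\,\nabla^2\eta(P)\,B^{-1}\,\nabla^2U\big)\,dx
=\int_{\R^d}\nabla^2\eta:d\Sigma .
$$
Thus $\dv\dv\Sigma=0$. By (c), $\mu_\rho$ is carried by a Borel set $Z$ with $\tr\Sigma(Z)=0$. As $\nabla^2U\ge0$, this means that $\nabla^2U=0$ a.e. in $P^{-1}(Z)$. Now (a) follows from \eqref{crit}.
\end{proof}

We can now verify the assertion made after Theorem \ref{thm:main}. Suppose that $\mu_\rho$ is carried by a Borel set $Z$ which meets every rectifiable curve in a set of length zero. The restriction of $P$ to a line is a Lipschitz curve. By the area formula, its derivative vanishes at almost every point of the line that is mapped into $Z$. By Fubini's theorem $\nabla P=0$ a.e. in $P^{-1}(Z)$. So $\rho$ is a characteristic function by \eqref{crit}, and $\mu_\rho$ is pointed.

\subsection{Proofs of the remaining results}

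\begin{proof}[Proof of Theorem \ref{thm:grains}]
We start with (ii). Let $\rho$ be the admissible function with $\mu_\rho=\sum_jv_j\delta_{p_j}$. Choose representatives $p_j\in\R^d$, and let $Z$ be the countable set of all $p_j$, together with their translates by $\Lambda$ if $X=\T$. The gradient of a Lipschitz map vanishes almost everywhere on each level set, so $\rho=\chi_{P^{-1}(Z)}$ by \eqref{crit}. The sets $P^{-1}(p)$, $p\in Z$, are compact, convex and pairwise disjoint. In particular, $K_j=P^{-1}(p_j)$ projects injectively into $X$, and $|K_j|=\mu_\rho(\{p_j\})=v_j$. Uniqueness is part of Proposition \ref{prop:exist}.

Suppose that $p_j$ is isolated in $\supp\mu_\rho$. By the continuity of $P$, there is an open neighborhood $O$ of $K_j$ such that $\rho=0$ a.e. in $O\setminus K_j$. By \eqref{argmax}, the $C^{1,1}$ function
$$
w=q(\cdot-p_j)+N_\rho^\sharp(p_j)-N_\rho
$$
is nonnegative and vanishes exactly on $K_j$. It solves the obstacle problem $\Delta w=\chi_{\{w>0\}}$ in $O$. The theorems of Caffarelli \cite{Ca} and of Kinderlehrer and Nirenberg \cite{KN} state that the free boundary of a nonnegative solution of this problem is a real analytic hypersurface near each point at which $\{w=0\}$ has positive Lebesgue density. This applies at every point of $\p K_j$, because $K_j$ is convex and has interior points. A compact analytic hypersurface contains no segment, so $K_j$ is strictly convex.

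We turn to (i). If $\mu_\Om$ is purely atomic, then by (ii) the set $\Om$ agrees up to a null set with the union of the interiors of the $K_j$. Conversely, let $\Om$ be open. Since $\nabla P=0$ a.e. in $\Om$, the map $P$ is constant on each of its countably many components, and $\mu_\Om$ is purely atomic.

Suppose that $\Om$ has finite perimeter. In any cube the function $\chi_\Om P$ is bounded and has bounded variation, and its derivative is $P\otimes D\chi_\Om$. So it is a special function of bounded variation, its approximate gradient is zero, and its jump set has finite $(d-1)$-dimensional measure. Such a function takes only countably many values outside a null set \cite[Theorem 4.23]{AFP}. Hence $\mu_\Om$ is purely atomic.

To prove (iii), let $\Om'$ be a second set as in (ii), whose grains $K_j'$ have the same volumes and centroids as the $K_j$. If $X=\T$, we choose representatives of $K_j$ and $K'_j$ whose centroids coincide in $\R^d$. Let $U=q-N_\Om$ and $U'=q-N_{\Om'}$. On $K_j$ the convex function $U$ agrees with an affine function $\ell_j$, and $U\ge\ell_j$ everywhere. Therefore
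$$
\int_{K_j}U\,dx=\int_{K_j}\ell_j\,dx=\int_{K_j'}\ell_j\,dx\le\int_{K_j'}U\,dx .
$$
In the same way $\int_{K_j'}U'\,dx\le\int_{K_j}U'\,dx$. We add the two inequalities, note that $U-U'=N_{\Om'}-N_\Om$ is a bounded function on $X$, and sum over $j$. The result is
$$
\int_X(\chi_\Om-\chi_{\Om'})(N_{\Om'}-N_\Om)\,dx\le0 .
$$
By the identity in \eqref{energy}, $\Om=\Om'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vig}]
If $\Om\subset\T$ is open, connected and $Q$-optimal, then $P:\T\to\T$ is constant on $\Om$, so $\mu_\Om=m\delta_p$ for some $p$. A translation of $\Om$ translates $\mu_\Om$ by the same vector, so we may assume $p=0$. Existence, uniqueness, strict convexity and analyticity now follow from Theorem \ref{thm:grains}(ii). The set $-\Om$ is $Q$-optimal with the same measure, and hence equals $\Om$. Thus $N_\Om$ is even, $P$ is odd, and the grain $P^{-1}(0)$ is symmetric.
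\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
If admissible functions $\rho_n$ converge weakly-$*$ to $\rho$, then $N_{\rho_n}\to N_\rho$ in $C^1(\T)$. Hence $\rho$ is admissible, the corresponding maps $P$ converge uniformly, and $\mu_{\rho_n}\to\mu_\rho$. So the admissible functions form a compact metrizable space, on which $\rho\mapsto\mu_\rho$ is continuous. By Proposition \ref{prop:exist} this map is a bijection onto the nonnegative measures of mass $m$, and therefore a homeomorphism.

Measures with finite support are dense, so (ii) implies (iii) by Theorem \ref{thm:grains}. Lemma \ref{lem:equality} shows that (iii) implies (i), and Proposition \ref{prop:convex} shows that (i) implies (ii).
\end{proof}

\section*{Conclusion}

A two-phase geometry that attains a Hashin--Shtrikman bound on the conductivity or on the bulk modulus is determined by the tensor it attains and by the distribution of its centers. The distributions that occur are exactly the pointed measures. The coated spheres, the Vigdergauz structures and the E-inclusions with finitely many components all correspond to atomic measures. We have not treated the bounds on the shear modulus. Their attainment involves the biharmonic potential as well, and our method does not decide whether a set with finitely many grains can attain them in three dimensions.

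\end{document}
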